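\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{stp}[thm]{Setup}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\parname}{}
\newtheorem{parx}[thm]{\parname}
\newenvironment{para}[1]{\renewcommand{\parname}{#1}\begin{parx}}{\end{parx}}

\newcommand{\IC}{\mathrm{IndCoh}}
\newcommand{\QC}{\mathrm{QCoh}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\ssupp}{\mathrm{SS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
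\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\begin{document}

\title[Compact generation with prescribed singular support]{Compact generation with prescribed singular support for a quasi-smooth stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compact generation; derived stack; gerbe; ind-coherent sheaf; pure injective object; singular support; telescope conjecture; tensor embedding.}
\subjclass[2020]{14A30, 14F08, 18G80}

\begin{abstract}
The tensor embedding describes pure injective objects as injective functors, provided that there are enough small objects to tensor with. For sheaves on a stack, producing these objects is the main difficulty. Let $Z$ be a quasi-compact, quasi-smooth derived stack with affine stabilizers in characteristic zero, and let $Y$ be any closed conical subset of its stack of singularities. We prove that the category $\IC_Y(Z)$ of ind-coherent sheaves with singular support in $Y$ is generated by its coherent objects. This answers a question left open by Arinkin and Gaitsgory. No quotient presentation, good moduli space, or resolution property is assumed. We deduce a classification of the thick subcategories of $\Coh(Z)$ that are stable under tensoring with perfect complexes, the corresponding telescope conjecture for $\IC(Z)$, and a description of the pure injective objects of $\IC_Y(Z)$. The proof rests on a local model for $Z$, which is built by killing obstruction classes with towers of gerbes.
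\end{abstract}

\maketitle

\section{Introduction}

A theorem of Gruson and Jensen, see \cite[Thm.~B.16]{JL}, says that for a ring $R$ the functor $M\mapsto(-\otimes_RM)|_{\text{mod-}R}$ matches the pure injective modules with the injective additive functors on finitely presented modules. Holm and Odaba\c{s}{\i} \cite[Thm.~D]{HO} proved the same for geometric purity in a Grothendieck cosmos that has a finitely presentable unit and is generated by dualizable objects. For quasi-coherent sheaves on a noetherian stack with affine stabilizers, the last hypothesis is the resolution property. It is restrictive: by Totaro \cite{Tot} and Gross \cite{Gro} it holds only for quotients of quasi-affine schemes by general linear groups. Krause's triangulated version of the theorem \cite{Kr00} needs only compact generation. So one wants to know which categories of sheaves on a stack are compactly generated.

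Let $Z$ be a quasi-compact derived stack of finite type in characteristic zero, with affine stabilizers. Three kinds of categories have been studied.

\begin{itemize}
\item[($*$)] The quasi-coherent derived category $\QC(Z)$. Drinfeld and Gaitsgory asked whether it is compactly generated \cite[0.3.3]{DG}. Positive answers are known, for instance, when $Z$ is smooth \cite{DG}, and for classical stacks that are \'etale-locally quotients as above \cite{HR17} or have a good moduli space \cite{AHR}.

\item[($**$)] The category $\IC(Z)$ of ind-coherent sheaves. For a separated noetherian scheme this is the homotopy category of injective sheaves \cite{Kr05}. It is always generated by the category $\Coh(Z)$ of coherent complexes \cite[Thm.~3.3.5]{DG}.

\item[($*{*}*$)] If $Z$ is quasi-smooth, Arinkin and Gaitsgory \cite{AG} attach a subcategory $\IC_Y(Z)$ of $\IC(Z)$ to each closed conical subset $Y$ of the stack of singularities $\Sing(Z)$. The zero section gives ($*$), and the whole of $\Sing(Z)$ gives ($**$). The intermediate categories form the spectral side of the geometric Langlands correspondence, and the quotients by them are Toda's Donaldson--Thomas categories \cite{Toda}. Compact generation was proved for schemes and for global complete intersections in \cite[\S4 and \S9]{AG}, and for stacks with a good moduli space in \cite{Toda}. The general case was left open in \cite[\S8]{AG}.
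\end{itemize}

We settle the question in ($*{*}*$). In the following statements, $Z$ is quasi-smooth and satisfies the conventions in \ref{stacks}. The main result is Theorem~\ref{main}.

\begin{thmA}
For every closed conical subset $Y\subseteq\Sing(Z)$, the category $\IC_Y(Z)$ is compactly generated by the coherent complexes with singular support in $Y$.
\end{thmA}

On an affine chart, generators are obtained by taking cones of cohomological operators. These operators need not glue, and when the stabilizers are not reductive one cannot appeal to the local structure theorem of Alper, Hall, and Rydh \cite{AHR}. In Section~\ref{sec:model} we construct a substitute. Along a dense open part of any irreducible closed substack of $Z$, we find a quasi-smooth morphism
\[
f\colon \Spec_B\Sym(\V^\vee[1])\longrightarrow Z
\]
from a stack on which Koszul duality holds globally. The morphism $f$ is neither flat nor representable in general, but it induces an isomorphism on the fibres of $\Sing$, and $f_*$ preserves coherence over a suitable open substack of $Z$. All obstructions to the construction of $f$ lie in cohomological degree at least two. We kill them by passing to gerbes banded by vector bundles, in the spirit of Sullivan's construction of $1$-minimal models \cite{Sul}. In Section~\ref{sec:generation} we extend the resulting generators to all of $Z$, by an argument adapted from Efimov \cite[Prop.~3.3]{Efi}.

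In Section~\ref{sec:thick} we show that singular support accounts for all subcategories of the expected kind. Call a subcategory \emph{stable} if it is closed under tensoring with perfect complexes, and write $\Sigma(Z)$ for the topological space of $\Sing(Z)/\mathbb{G}_m$. The next two statements are contained in Theorem~\ref{classification}.

\begin{thmB}
Singular support gives a bijection between the stable thick subcategories of $\Coh(Z)$ and the specialization closed subsets of $\Sigma(Z)$.
\end{thmB}

\begin{thmC}
Every stable smashing subcategory of $\IC(Z)$ is generated by coherent complexes.
\end{thmC}

The closest earlier results are those of Stevenson \cite{Ste} for singularity categories of complete intersection schemes, and those of Hall and Rydh \cite{HRtel} for $\QC$ of a stack that is assumed to have enough perfect complexes. Our local input is the stratification theory of Benson, Iyengar, and Krause \cite{BIK11}.

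In Section~\ref{sec:tensor} we return to the tensor embedding. Theorem~\ref{tensor} contains the following counterpart of \cite[Thm.~D]{HO}, which needs no vector bundles on $Z$.

\begin{thmD}
The functor $M\mapsto H^0\Gamma(Z,-\otimes^!M)$ is an equivalence from the pure injective objects of $\IC_Y(Z)$ to the injective objects among the additive functors from $\Coh_Y(Z)$ to abelian groups.
\end{thmD}

The roles of the hypotheses are discussed in Remark~\ref{final}.

\section{Preliminaries}

This section records the results from the literature that we use. Categories of complexes are stable $\infty$-categories, functors between them are derived, and gradings are cohomological. We write $\Loc(\mathcal{C})$ for the localizing subcategory generated by $\mathcal{C}$, and $\Hom^*$ for the graded group of morphisms.

\begin{para}{Stacks}\label{stacks}
We work over an algebraically closed field $k$ of characteristic zero. A \emph{stack} is a derived algebraic stack, almost of finite type over $k$, which is QCA in the sense of \cite{DG}: it is quasi-compact and quasi-separated, and its geometric points have affine automorphism groups. Its classical truncation is $Z_\cl$. A \emph{chart} is a smooth morphism $a\colon S\to Z$ with $S$ affine.

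A stack or a morphism is \emph{quasi-smooth} if its cotangent complex $\LL$ is perfect of amplitude $[-1,1]$. Quasi-smooth morphisms have finite Tor-dimension. A quasi-smooth stack is covered by \emph{standard charts}, where $S=X\times_{\mathbb{A}^c}0$ is the derived zero locus of $c$ functions on a smooth affine variety $X$.
\end{para}

\begin{exa}
Local complete intersection stacks are quasi-smooth. So are derived stacks of local systems on a curve, and quasi-compact open substacks of the derived stack of coherent sheaves on a smooth projective surface.
\end{exa}

\begin{para}{Ind-coherent sheaves {\normalfont(\cite{DG,Gai})}}\label{indcoh}
Let $\Coh(Z)\subseteq\QC(Z)$ consist of the complexes with bounded coherent cohomology.
\begin{enumerate}
\item[(a)] The functor $\Gamma(Z,-)$ on $\QC(Z)$ preserves colimits \cite[Thm.~1.4.2]{DG}. The category $\IC(Z)$, defined as the limit over all charts, equals $\Ind(\Coh(Z))$ \cite[Thm.~3.3.5]{DG}. It is a module over $\QC(Z)$.
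\item[(b)] Every morphism $f$ has a pullback $f^!$. If $f$ has finite Tor-dimension, then $f^*$ preserves $\Coh$. Its ind-extension, again written $f^*$, has a colimit preserving right adjoint $f_*$. If $f$ is also representable, then $f_*f^*M\simeq f_*\Oo\otimes M$. If $f$ is quasi-smooth, then $f^!$ and $f^*$ differ locally by a shift; see \cite[\S7]{Gai}.
\item[(c)] Let $i\colon W\to Z$ be a closed embedding with open complement $j\colon U\to Z$. Then $j^*$ is a localization. Its kernel is generated by $i_*\Coh(W)$, and $i^!$ is conservative on this kernel; see \cite[\S4.1]{Gai} and \cite[\S3]{DG}.
\end{enumerate}
\end{para}

\begin{para}{Singular support {\normalfont(\cite{AG})}}\label{ss}
For quasi-smooth $Z$, the stack of singularities is
\[
\pi\colon\Sing(Z)=\Spec_{Z_\cl}\Sym\,H^1(\LL_Z^\vee)\longrightarrow Z_\cl .
\]
Its formation commutes with smooth base change. Its closed conical subsets are the closed subsets of the noetherian space $\Sigma(Z)=|\Sing(Z)/\mathbb{G}_m|$.

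For a chart $S$, the ring $R_S=\Gamma(\Sing(S),\Oo)$, with $H^1(\LL_S^\vee)$ placed in degree $2$, acts on $\IC(S)$ by natural transformations. If $C$ and $C'$ are coherent, then $\Hom^*(C,C')$ is finitely generated over $R_S$. The \emph{singular support} $\ssupp(C)$ is the support of $\Hom^*(C,C)$.

Let $Y\subseteq\Sing(Z)$ be closed and conical, with preimage $Y_S$ in $\Sing(S)$. An object $M$ lies in $\IC_Y(Z)$ if, for all charts $a\colon S\to Z$ and all $G\in\Coh(S)$, every homogeneous element of $R_S$ that vanishes on $Y_S$ acts locally nilpotently on $\Hom^*(G,a^*M)$. It suffices to test a covering family of charts. Put $\Coh_Y=\Coh\cap\IC_Y$. We keep the letter $Y$ when we restrict to an open substack. The following facts are from \cite[\S\S3--8]{AG}.
\begin{enumerate}
\item[(a)] There is a functorial triangle $\Gamma_YM\to M\to L_YM$, where $\Gamma_Y$ is right adjoint to the inclusion of $\IC_Y(Z)$. It commutes with colimits and with smooth pullback, and $\Gamma_Y\Gamma_{Y'}\simeq\Gamma_{Y\cap Y'}$. On charts it is the local cohomology triangle of \cite{BIK08}. In the situation of \ref{indcoh}(c) one has $L_{\pi^{-1}W}\simeq j_*j^*$.
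\item[(b)] The functor $\DD=\sHom(-,\Oo_Z)$ is a duality on $\Coh(Z)$ and preserves singular support. It differs from Serre duality by a shifted line bundle.
\item[(c)] If $Y$ is the zero section, then $\IC_Y(Z)\simeq\QC(Z)$ and $\Coh_Y(Z)=\Perf(Z)$.
\item[(d)] Let $g\colon T\to S$ be a quasi-smooth morphism of affine quasi-smooth schemes such that the induced map $\Sing(S)\times_{S_\cl}T_\cl\to\Sing(T)$ is an isomorphism. Let $Y_T$ be the preimage of a closed conical subset $Y_S$. Then $g^*$ maps $\IC_{Y_S}(S)$ to $\IC_{Y_T}(T)$, and $g_*$ maps $\IC_{Y_T}(T)$ to $\IC_{Y_S}(S)$. This is a special case of \cite[Prop.~7.1.3]{AG}, combined with \ref{indcoh}(b).
\item[(e)] The skyscraper sheaf at a closed point $z$ of a chart has singular support $\pi^{-1}(z)$.
\end{enumerate}
\end{para}

\begin{para}{Koszul duality {\normalfont(\cite[\S5 and \S9]{AG})}}\label{koszul}
Let $\V$ be a vector bundle on a smooth stack $B$, and set
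\[
B[\V]=\Spec_B\Sym(\V^\vee[1]),\qquad \Ss=\Sym(\V[-2]).
\]
The stack $B[\V]$ is quasi-smooth. Its classical truncation is the zero section $s\colon B\to B[\V]$, and $\Sing(B[\V])=\Spec_B\Sym\,\V$. The functor $s^!$ lifts to an equivalence
\[
\kappa\colon\IC(B[\V])\stackrel{\simeq}{\longrightarrow}\{\Ss\text{-modules in }\QC(B)\},
\]
which commutes with smooth base change in $B$ and sends $s_*E$ to $\Ss\otimes E$. An object $M$ has singular support in $Y$ if and only if the $\Sym\,\V$-module $H^*(\kappa M)$ is supported on $Y$.
\end{para}

\begin{para}{Localization {\normalfont(\cite{Nee})}}\label{neeman}
Let $\mathcal{T}=\Ind(\mathcal{T}^c)$ be compactly generated, and let $\mathcal{C}\subseteq\mathcal{T}^c$ be thick. Then $\Loc(\mathcal{C})=\Ind(\mathcal{C})$, its intersection with $\mathcal{T}^c$ is $\mathcal{C}$, and $\mathcal{T}/\Loc(\mathcal{C})\simeq\Ind(\mathcal{T}^c/\mathcal{C})$. If $P$ is compact in this quotient, then $P\oplus P[1]$ is the image of an object of $\mathcal{T}^c$.
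\end{para}

\section{Gerbes and local models}\label{sec:model}

We show in Proposition~\ref{kill} that cohomology classes of degree at least two can be killed by morphisms whose direct images preserve coherence. We then use this to construct the local models.

\begin{dfn}
A \emph{base} is a smooth irreducible stack. A \emph{refinement} of a base $B$ is a composite $B'\to B$ of finitely many morphisms, each of which is either the inclusion of a nonempty open substack or a gerbe banded by a vector bundle. A base is \emph{good} if it has a quasi-affine morphism to some $B\mathrm{GL}_n$.
\end{dfn}

A gerbe banded by a vector bundle is smooth, induces a homeomorphism, and extends the stabilizers by vector groups. Hence the source of a refinement is again a base.

\begin{lem}\label{bases}
Let $B$ be a base.
\begin{enumerate}
\item[(a)] Every refinement factors as $B'\xrightarrow{p}B^\circ\subseteq B$, where $B^\circ$ is open, $p$ is smooth and surjective, and $p_*\Coh(B')\subseteq\Coh(B^\circ)$.
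\item[(b)] Some nonempty open substack of $B$ is good.
\item[(c)] If $B$ is good, then it has affine diagonal, every quasi-coherent sheaf on $B$ is a quotient of a sum of vector bundles, and the vector bundles generate $\QC(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a): Open substacks of a gerbe are preimages of open substacks of its target. So $B'$ is a tower of gerbes over some open $B^\circ$, and it suffices to treat one gerbe. Locally on the target it has the form $T\times B\mathbb{G}_a^r\to T$ with $T$ affine. A coherent sheaf on $T\times B\mathbb{G}_a^r$ is a finitely generated $\Oo_T$-module with $r$ commuting nilpotent endomorphisms. Its direct image is the Koszul complex of these endomorphisms, which is bounded and coherent.

(b): By \cite[Prop.~2.6]{HR15}, a classical stack with affine stabilizers has a finite stratification whose strata are quasi-affine over stacks $B\mathrm{GL}_n$. Take the dense stratum.

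(c): These properties hold for $B\mathrm{GL}_n$. They pass along a quasi-affine morphism $h$, since $h$ is separated, the underived counit $h^*h_*\to\mathrm{id}$ is surjective, and the derived functor $h_*$ is conservative.
\end{proof}

\begin{prp}\label{kill}
Let $B$ be a base and let $N\in\Coh(B)$ have cohomology in degrees $\leq-2$. For every $\alpha\in H^0(B,N)$ there is a refinement $q\colon B'\to B$ with $q^*\alpha=0$.
\end{prp}

\begin{proof}
First let $N=E[n]$ for a vector bundle $E$, so that $\alpha\in H^n(B,E)$ with $n\geq2$. We use induction on $n$, for all bases at once. If $n=2$, then $\alpha$ classifies a gerbe $q\colon B'\to B$ banded by $E$. Its pullback to $B'$ has a section, so $q^*\alpha=0$.

Let $n>2$. We may assume that $B$ is good. As $B$ has affine diagonal, $\alpha$ is represented by a Yoneda extension of quasi-coherent sheaves. So it vanishes in $\Ext^n(X,E)$ for some epimorphism $X\to\Oo_B$. By Lemma~\ref{bases}(c) we may take $X$ to be a vector bundle, and then the kernel $K$ is a vector bundle as well. Now $\alpha$ is the image under the connecting map of a class
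\[
\alpha'\in\Ext^{n-1}(K,E)=H^{n-1}(B,K^\vee\otimes E).
\]
A refinement that kills $\alpha'$ also kills $\alpha$.

For general $N$, shrink $B$ so that the cohomology sheaves of $N$ are vector bundles. Let $H^{-n}(N)$ be the top nonzero one, and kill the image of $\alpha$ in $H^n(B,H^{-n}(N))$. Refinements are flat, so the pullback of $\alpha$ comes from the pullback of $\tau^{<-n}N$. This complex has fewer nonzero cohomology sheaves, and we conclude by induction.
\end{proof}

\begin{stp}
In the rest of this section, $Z$ is a quasi-smooth stack and $W$ is a nonempty reduced closed substack.
\end{stp}

\begin{prp}\label{model}
There are an open substack $U\subseteq Z$ containing $Z\setminus W$, a good base $B$, a vector bundle $\V$ on $B$, and a morphism $f\colon B[\V]\to U$ with the following properties.
\begin{enumerate}
\item[(1)] The stack $W^\circ=W\cap U$ is a base. The restriction of $f$ to $B$ is the composite $B\xrightarrow{p}W^\circ\xrightarrow{i}U$, where $p$ is a surjective refinement.
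\item[(2)] The morphism $f$ is quasi-smooth, and it induces an isomorphism
\[
\Sing(Z)\times_{Z_\cl}B\stackrel{\cong}{\longrightarrow}\Sing(B[\V]).
\]
\end{enumerate}
\end{prp}

\begin{proof}
Start with a smooth irreducible open substack $B\subseteq W$ on which the cohomology sheaves of the restriction of $\LL_Z$ are vector bundles. Let $g\colon B\to Z$ be the inclusion, and define $\V$ by $\V^\vee=H^{-1}(g^*\LL_Z)$. We will refine $B$ finitely many times. Each time we pull back all data constructed so far and keep the notation.

The algebra $\Sym(\V^\vee[1])$ has cohomology $\bigwedge^m\V^\vee$ in degree $-m$. Let
\[
B=Z_0\longrightarrow Z_1\longrightarrow\cdots\longrightarrow Z_c=B[\V],\qquad c=\operatorname{rank}\V,
\]
be the relative spectra of its Postnikov truncations. The stack $Z_1$ is the trivial square-zero extension of $B$ by $\V^\vee[1]$. For every $m$, the map $Z_{m-1}\to Z_m$ is a square-zero extension by $(\bigwedge^m\V^\vee)[m]$; see \cite[Cor.~7.4.1.28]{HA}. The tower commutes with refinement of $B$. We extend $g$ along it, using the obstruction theory of \cite[Ch.~1]{GR}.

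Extensions of $g$ to $Z_1$ correspond to morphisms $\delta\colon g^*\LL_Z\to\V^\vee[1]$. We want one that is the identity on $\tau^{\leq-1}g^*\LL_Z=\V^\vee[1]$. The obstruction lies in
\[
\Hom(\tau^{\geq0}g^*\LL_Z,\V^\vee[2])=H^0\big(B,(\tau^{\geq0}g^*\LL_Z)^\vee\otimes\V^\vee[2]\big).
\]
The complex on the right has cohomology in degrees $-3$ and $-2$. By Proposition~\ref{kill}, such a $\delta$ exists after a refinement.

Now let $m\geq2$, and suppose that $g$ has been extended to $Z_{m-1}$. The obstruction to an extension to $Z_m$ lies in
\[
H^0\big(B,\,g^*\LL_Z^\vee\otimes(\textstyle\bigwedge^m\V^\vee)[m+1]\big),
\]
and it is compatible with refinement. Since $g^*\LL_Z^\vee$ lives in degrees $\leq1$, this complex lives in degrees $\leq-m\leq-2$. So the obstruction vanishes after a refinement. After $c$ steps we have a morphism $f\colon B[\V]\to Z$. Shrink $B$ once more to make it good. Let $W^\circ$ be the image of $B$, which is open in $W$, and put $U=Z\setminus(W\setminus W^\circ)$. Then (1) holds.

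We have $s^*\LL_{B[\V]}\simeq\LL_B\oplus\V^\vee[1]$, and $\LL_B$ has amplitude $[0,1]$. The second component of the differential $g^*\LL_Z\to s^*\LL_{B[\V]}$ depends only on the restriction of $f$ to $Z_1$, and it is $\delta$. Hence at every geometric point of $B$ the differential is an isomorphism on $H^{-1}$. This gives the isomorphism in (2). It also shows that the fibres of $\LL_f$ have no cohomology below degree $-1$, so $f$ is quasi-smooth.
\end{proof}

\begin{prp}\label{transfer}
Let $f\colon B[\V]\to U$ be as in Proposition~\ref{model}. Let $Y\subseteq\Sing(Z)$ be closed and conical, and let $Y'$ be its preimage in $\Sing(B[\V])$.
\begin{enumerate}
\item[(a)] The functor $f^*$ maps $\IC_Y(U)$ to $\IC_{Y'}(B[\V])$.
\item[(b)] If $M\in\IC(U)$ vanishes outside $W^\circ$ and $f^*M=0$, then $M=0$.
\item[(c)] The functor $f_*$ maps $\Coh_{Y'}(B[\V])$ to $\Coh_Y(U)$.
\item[(d)] For every $C\in\Coh_{Y'}(B[\V])$ there is an object $f_\sharp C\in\Coh_Y(U)$ such that $\Hom^*(f_\sharp C,M)\cong\Hom^*(C,f^*M)$ for all $M\in\IC(U)$.
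\end{enumerate}
\end{prp}

\begin{proof}
For a chart $a\colon S\to U$, write $h\colon Z'_S\to S$ for the base change of $f$. For a chart $b\colon T\to Z'_S$, the composite $g=hb\colon T\to S$ satisfies the hypotheses of \ref{ss}(d), by Proposition~\ref{model}(2).

(a): The schemes $T$ cover $B[\V]$, so this follows from \ref{ss}(d).

(b): By \ref{indcoh}(b) we have $f^!M=0$, and hence $p^!i^!M=s^!f^!M=0$. As $p$ is smooth and surjective, $i^!M=0$. Now apply \ref{indcoh}(c).

(c): Every object of $\Coh(B[\V])$ is a finite extension of objects from $s_*\Coh(B)$. Since $f_*s_*=i_*p_*$, Lemma~\ref{bases}(a) shows that $f_*$ preserves coherence.

Let $C\in\Coh_{Y'}(B[\V])$, and write $C_S$ for its pullback to $Z'_S$, so that $a^*f_*C\simeq h_*C_S$. Let $G\in\Coh(S)$, and let $y\in R_S$ be homogeneous and vanish on $Y_S$. Put
\[
\mathcal{H}=\sHom(h^*G,C_S)\in\QC(Z'_S).
\]
The action of $y$ on $G$ induces a graded endomorphism of $\mathcal{H}$; let $\mathcal{H}[y^{-1}]$ be its telescope. The stack $Z'_S$ is QCA, so \ref{indcoh}(a) gives
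\[
\Hom^*(G,h_*C_S)[y^{-1}]\cong H^*\Gamma(Z'_S,\mathcal{H}[y^{-1}]).
\]
We must show that this group is zero, and it suffices to prove that $\mathcal{H}[y^{-1}]$ vanishes on every chart $b\colon T\to Z'_S$. Its cohomology there is
\[
\Hom^*(g^*G,b^*C_S)[y^{-1}]\cong\Hom^*(G,g_*b^*C_S)[y^{-1}].
\]
This is zero because $g_*b^*C_S$ lies in $\IC_{Y_S}(S)$ by \ref{ss}(d).

(d): Set $f_\sharp C=\DD f_*\DD C$. It lies in $\Coh_Y(U)$ by (c) and \ref{ss}(b). As $f$ has finite Tor-dimension, $f^*$ commutes with $\DD$. For coherent $M$ we get natural equivalences of mapping complexes
\[
\Hom(f_\sharp C,M)\simeq\Hom(\DD M,f_*\DD C)\simeq\Hom(\DD f^*M,\DD C)\simeq\Hom(C,f^*M).
\]
Both outer terms commute with filtered colimits in $M\in\IC(U)$, which gives the general case.
\end{proof}

\section{Compact generation for a quasi-smooth stack}\label{sec:generation}

The goal of this section is Theorem~\ref{main}. We first prove it for the local models, and then show how generators extend from an open substack.

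\begin{stp}
In the rest of the paper, $Z$ is a quasi-smooth stack as in \ref{stacks}.
\end{stp}

\begin{lem}\label{split}
Let $\V$ be a vector bundle on a good base $B$, and let $Y'\subseteq\Sing(B[\V])$ be closed and conical. If $M\in\IC_{Y'}(B[\V])$ is right orthogonal to $\Coh_{Y'}(B[\V])$, then $M=0$.
\end{lem}

\begin{proof}
We use the notation of \ref{koszul}. By Lemma~\ref{bases}(c) there are finitely many morphisms $\mathcal{E}_n\to\Sym^n\V$ from vector bundles whose images generate an ideal defining $Y'$. Let
\[
Q=\Ss\otimes\Sym\big(\textstyle\bigoplus_n\mathcal{E}_n[1-2n]\big)
\]
be the associated Koszul complex. On a chart of $B$ where the $\mathcal{E}_n$ are trivial, $Q$ is the iterated cone $\Ss/(y_1,\dots,y_t)$ on homogeneous elements that define $Y'$.

For a vector bundle $E$, the module $Q\otimes E$ is a finite extension of shifts of modules $\Ss\otimes E'$, with $E'$ a vector bundle. Its cohomology is supported on $Y'$. So $\kappa^{-1}(Q\otimes E)$ lies in $\Coh_{Y'}(B[\V])$. By hypothesis, $\sHom_\Ss(Q,\kappa M)\in\QC(B)$ is therefore right orthogonal to all shifts of vector bundles, and hence it is zero.

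On a chart as above, put $N_l=\Hom_\Ss(\Ss/(y_1,\dots,y_l),\kappa M)$. Then $N_t=0$. Moreover, $N_l$ is the fibre of the action of $y_l$ on $N_{l-1}$, and this action is locally nilpotent on cohomology. So $N_l=0$ implies $N_{l-1}=0$. We conclude that $N_0=\kappa M$ vanishes on the chart.
\end{proof}

Efimov \cite[Prop.~3.3]{Efi} proved that a dualizable category is compactly generated if it is an extension of two compactly generated ones. The next lemma is the form of his result that we need, and we give a direct proof.

\begin{lem}\label{extend}
Let $j\colon U\to Z$ be an open substack with complement $W'$, and let $Y\subseteq\Sing(Z)$ be closed and conical. Put $Y_0=Y\cap\pi^{-1}W'$, and assume that $\IC_{Y_0}(Z)$ is generated by $\Coh_{Y_0}(Z)$. Then every $P\in\Coh_Y(U)$ is a direct summand of $j^*E$ for some $E\in\Coh_Y(Z)$.
\end{lem}

\begin{proof}
After replacing $P$ by $P\oplus P[1]$, we have $P\simeq j^*F$ with $F\in\Coh(Z)$, by \ref{indcoh}(c) and \ref{neeman}. Put $G=\Gamma_YF$. The map $G\to F$ is an isomorphism over $U$, so $N=j_*P$ is identified with both $j_*j^*G$ and $j_*j^*F$. By \ref{ss}(a), the cone $T$ of $G\to N$ lies in $\IC_{Y_0}(Z)$. By assumption it is a filtered colimit of objects $T_\lambda\in\Coh_{Y_0}(Z)$.

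Set $G_\lambda=N\times_TT_\lambda$. The triangle $G\to G_\lambda\to T_\lambda$ shows that $G_\lambda\in\IC_Y(Z)$. The maps $G_\lambda\to N$ are isomorphisms over $U$, and $N$ is the colimit of the $G_\lambda$. Since $F$ is compact, the unit $F\to N$ factors through a morphism $\varphi\colon F\to G_\lambda$ for some $\lambda$. Form the pushout $F'=F\sqcup_GG_\lambda$, with structure maps
\[
u\colon F\longrightarrow F'\qquad\text{and}\qquad w\colon G_\lambda\longrightarrow F'.
\]
The cone of $u$ is $T_\lambda$, so $F'$ is coherent. Let $E\in\Coh(Z)$ be the cone of
\[
u-w\varphi\colon F\longrightarrow F'.
\]

The functor $L_Y$ annihilates $T_\lambda$ and $G_\lambda$. Thus $L_Y(u)$ is invertible and $L_Y(w\varphi)=0$. It follows that $L_YE=0$, that is, $E\in\Coh_Y(Z)$.

The canonical map $G\to G_\lambda$ and the composite $G\to F\xrightarrow{\varphi}G_\lambda$ agree after composition with $G_\lambda\to N$, so they agree over $U$. As $G\to F$ is an isomorphism over $U$, we get $j^*u=j^*(w\varphi)$. Hence $j^*E\simeq P\oplus P[1]$.
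\end{proof}

\begin{thm}\label{main}
For every closed conical subset $Y\subseteq\Sing(Z)$ one has
\[
\IC_Y(Z)=\Ind(\Coh_Y(Z)).
\]
\end{thm}

\begin{proof}
The objects of $\Coh_Y(Z)$ are compact. So it suffices to show that an object $M\in\IC_Y(Z)$ vanishes if it is right orthogonal to $\Coh_Y(Z)$.

The set $W=\pi(Y)$ is closed, being the intersection of $Y$ with the zero section, and $M$ vanishes outside $W$. We use noetherian induction on $W$, and may assume that $W$ is nonempty. Choose $j\colon U\to Z$ and $f\colon B[\V]\to U$ as in Proposition~\ref{model}. The complement $W'$ of $U$ is a proper closed subset of $W$, so the theorem holds for $Y_0=Y\cap\pi^{-1}W'$.

The object $\Gamma_{\pi^{-1}W'}M\simeq\Gamma_{Y_0}M$ is right orthogonal to $\Coh_{Y_0}(Z)$, so it is zero. Thus $M\simeq j_*j^*M$, and for every $E\in\Coh_Y(Z)$ we have
\[
\Hom^*(j^*E,j^*M)\cong\Hom^*(E,M)=0 .
\]
By Lemma~\ref{extend}, the object $j^*M$ is right orthogonal to all of $\Coh_Y(U)$.

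Parts (a) and (d) of Proposition~\ref{transfer} now show that $f^*j^*M$ lies in $\IC_{Y'}(B[\V])$ and is right orthogonal to $\Coh_{Y'}(B[\V])$. It vanishes by Lemma~\ref{split}. Then $j^*M=0$ by Proposition~\ref{transfer}(b), and therefore $M=0$.
\end{proof}

The case of the zero section, see \ref{ss}(c), reads as follows.

\begin{cor}\label{perf}
One has $\QC(Z)=\Ind(\Perf(Z))$.\qed
\end{cor}

\begin{cor}\label{realize}
Every closed conical subset $Y\subseteq\Sing(Z)$ is the singular support of a coherent complex on $Z$.
\end{cor}

\begin{proof}
By taking direct sums, we may assume that $Y$ is irreducible in $\Sigma(Z)$. Let $W=\pi(Y)$, with its reduced structure. Choose a chart $a\colon S\to Z$ on which the preimage $W_S$ of $W$ is smooth and nonempty. The skyscraper sheaves at closed points of $W_S$ lie in the thick subcategory generated by $a^*\Oo_W$. So $\ssupp(a^*\Oo_W)=\pi^{-1}W_S$ by \ref{ss}(e), and this set contains $Y_S$.

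By \cite[Thms.~5.5 and 5.6]{BIK08}, the object $a^*\Gamma_Y\Oo_W$ has support exactly $Y_S$, in the sense of that paper. By Theorem~\ref{main} it is a colimit of objects $a^*C$ with $C\in\Coh_Y(Z)$. Hence a generic point of $Y_S$ lies in $\ssupp(a^*C)$ for one such $C$. Since $a$ is smooth, that point maps to the generic point of $Y$. So $\ssupp(C)=Y$.
\end{proof}

Toda \cite{Toda} considers a global and a local definition of the Donaldson--Thomas category of $\Sing(Z)\setminus Y$. The next result shows that their ind-completed forms always agree.

\begin{cor}
For closed conical $Y$, restriction to charts gives an equivalence
\[
\Ind\big(\Coh(Z)/\Coh_Y(Z)\big)\;\simeq\;\lim_{S\to Z}\,\Ind\big(\Coh(S)/\Coh_{Y_S}(S)\big),
\]
where the limit is over all charts and the smooth morphisms between them.
\end{cor}

\begin{proof}
By Theorem~\ref{main} and \ref{neeman}, the left-hand side is the essential image of $L_Y$ in $\IC(Z)$, and the same holds on each chart. Since $L_Y$ commutes with smooth pullback, an object lies in this image if and only if all its restrictions to charts do.
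\end{proof}

\section{Thick and smashing subcategories}\label{sec:thick}

A localizing subcategory $\Ll$ is \emph{smashing} if its inclusion has a right adjoint and its right orthogonal $\Ll^\perp$ is closed under coproducts. A localizing subcategory generated by compact objects is smashing. For a specialization closed subset $Y\subseteq\Sigma(Z)$ we write
\[
\Coh_Y(Z)=\{\,C\in\Coh(Z)\mid\ssupp(C)\subseteq Y\,\}.
\]

We begin with the affine case. This is essentially known, see \cite{Ste} for classical complete intersections, and we include the reduction to \cite{BIK11}.

\begin{prp}\label{affine}
Let $S$ be a standard chart. The thick subcategories of $\Coh(S)$ are the categories $\Coh_Y(S)$ with $Y$ specialization closed. Every smashing subcategory of $\IC(S)$ is generated by one of them.
\end{prp}

\begin{proof}
The category $\IC(S)$ is noetherian over $R_S$ and has full support, by \ref{ss}. By \cite[Thms.~6.1 and 6.3]{BIK11}, both assertions follow if $\IC(S)$ is stratified by $R_S$. As $R_S$ has finite Krull dimension, this amounts to the following statement \cite[\S\S3--4]{BIK11}: if $M$ and $N$ are $\pp$-local and $\pp$-torsion for a homogeneous prime $\pp$, and $M\neq0$, then $N\in\Loc(M)$.

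Write $S=X\times_{\mathbb{A}^c}0$ with $X=\Spec A$. Then $R_S$ is a quotient of $A[\chi_1,\dots,\chi_c]$. The operators $\chi_l$ come from the action of the group $0\times_{\mathbb{A}^c}0$ on $S$, so they commute with base change in $X$; see \cite[\S5]{AG}. Regard $\pp$ as a prime of $A[\chi_1,\dots,\chi_c]$, and put $\qq=\pp\cap A$. Inverting an element of $A\setminus\qq$ does not change the category of $\pp$-local objects. So we may assume that $X'=\Spec A/\qq$ is smooth and cut out by a regular sequence, with Koszul complex $K$.

Let $g\colon S'=X'\times_XS\to S$ be the projection, so that $g_*g^*\simeq K\otimes_A-$. As $M$ and $N$ are $\qq$-torsion,
\[
\Loc(M)=\Loc(g_*g^*M)\qquad\text{and}\qquad\Loc(N)=\Loc(g_*g^*N).
\]
In particular $g^*M\neq0$. The equations of $S$ vanish on $X'$, so $S'=X'[\Oo^c]$. By \ref{koszul}, $\IC(S')$ is the derived category of the formal dg algebra $(A/\qq)[\chi_1,\dots,\chi_c]$. It is stratified by this ring \cite[Thm.~8.1]{BIK11}. Both $g^*M$ and $g^*N$ are $\pp$-local and $\pp$-torsion, so $g^*N\in\Loc(g^*M)$. Applying $g_*$ gives $N\in\Loc(M)$.
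\end{proof}

Recall that a subcategory is called stable if it is closed under tensoring with $\Perf(Z)$.

\begin{thm}\label{classification}
The assignments $Y\mapsto\Coh_Y(Z)\mapsto\Loc(\Coh_Y(Z))$ are bijections between
\begin{enumerate}
\item[(i)] the specialization closed subsets of $\Sigma(Z)$,
\item[(ii)] the stable thick subcategories of $\Coh(Z)$, and
\item[(iii)] the stable smashing subcategories of $\IC(Z)$.
\end{enumerate}
\end{thm}

\begin{proof}
The map from (i) to (ii) is injective by Corollary~\ref{realize}. The map $\mathcal{C}\mapsto\Loc(\mathcal{C})$ from (ii) to (iii) is injective by \ref{neeman}. So it suffices to show that every stable smashing subcategory $\Ll$ has the form $\Loc(\Coh_Y(Z))$.

We first restrict $\Ll$ to a standard chart $a\colon S\to Z$. Put
\[
\Ll_S=\Loc(a^*\Ll)\qquad\text{and}\qquad\Nn_S=\Loc(a^*\Ll^\perp).
\]
Perfect complexes are dualizable, so $\Ll^\perp$ is stable. It is also localizing, so by Corollary~\ref{perf} it is closed under tensoring with all of $\QC(Z)$. For $N\in\Ll^\perp$ we get $a_*a^*N\simeq a_*\Oo_S\otimes N\in\Ll^\perp$. As $a_*$ preserves colimits, $a_*\Nn_S\subseteq\Ll^\perp$. By adjunction, $\Hom^*(\Ll_S,\Nn_S)=0$.

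Consequently, the objects $M\in\IC(S)$ that fit in a triangle $M'\to M\to M''$ with $M'\in\Ll_S$ and $M''\in\Nn_S$ form a localizing subcategory. It contains $a^*\Coh(Z)$, and hence, by Corollary~\ref{realize}, a coherent complex with singular support $\Sing(S)$. By Proposition~\ref{affine} it is all of $\IC(S)$. Thus $\Ll_S$ is smashing with orthogonal $\Nn_S$, and $a^*$ preserves the localization triangles. In particular,
\begin{equation}\label{local}
M\in\Ll\quad\Longleftrightarrow\quad a^*M\in\Ll_S\ \text{ for all standard charts }a\colon S\to Z.
\end{equation}

Let $V_S$ be the union of the singular supports of the coherent objects of $\Ll_S$. By Proposition~\ref{affine}, we have $\Ll_S=\Loc(\Coh_{V_S}(S))$. If $b\colon S'\to S$ is a smooth morphism of standard charts, then $\Ll_{S'}=\Loc(b^*\Ll_S)$, so $V_{S'}$ is the preimage of $V_S$. Fibre products of charts are covered by standard charts. It follows that the sets $V_S$ are the preimages of a single subset $Y\subseteq\Sigma(Z)$. This subset is specialization closed, because generizations lift along smooth morphisms.

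By \eqref{local} we have $\Coh_Y(Z)\subseteq\Ll$. It remains to show that an object $M\in\Ll$ vanishes if it is right orthogonal to $\Coh_Y(Z)$. For every closed subset $Y_1\subseteq Y$ of $\Sigma(Z)$, Theorem~\ref{main} gives $\Gamma_{Y_1}M=0$. By \ref{ss}(a), the object $a^*M$ is then right orthogonal to all $C\in\Coh(S)$ whose singular support maps into $Y_1$. Every $C\in\Coh_{V_S}(S)$ has this property for some $Y_1$, namely the closure of the images of the finitely many generic points of $\ssupp(C)$. So $a^*M$ lies in both $\Ll_S$ and $\Ll_S^\perp$. It vanishes for every standard chart, and hence $M=0$.
\end{proof}

\section{The tensor embedding with prescribed singular support}\label{sec:tensor}

Fix a closed conical subset $Y\subseteq\Sing(Z)$. Write $[\Coh_Y(Z),\mathsf{Ab}]$ for the Grothendieck category of additive functors from the homotopy category of $\Coh_Y(Z)$ to abelian groups. Write $\otimes^!$ for the tensor product of ind-coherent sheaves \cite{Gai}.

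\begin{dfn}
The \emph{tensor embedding} is the functor
\[
\Theta\colon\IC_Y(Z)\longrightarrow[\Coh_Y(Z),\mathsf{Ab}]\qquad\text{given by}\qquad M\longmapsto H^0\Gamma(Z,-\otimes^!M).
\]
A morphism $u$ in $\IC_Y(Z)$ is a \emph{pure monomorphism} if $\Theta(u)$ is a monomorphism. An object $M$ is \emph{pure injective} if every pure monomorphism with source $M$ splits.
\end{dfn}

As usual in the triangulated setting, $\Theta$ need not be faithful on arbitrary objects.

\begin{thm}\label{tensor}
The functor $\Theta$ reflects isomorphisms. It restricts to an equivalence from the pure injective objects in the homotopy category of $\IC_Y(Z)$ to the injective objects of $[\Coh_Y(Z),\mathsf{Ab}]$. Every object of $\IC_Y(Z)$ has a pure injective envelope.
\end{thm}

\begin{proof}
Let $\DD'$ denote Serre duality. For coherent $C$ one has $H^0\Gamma(Z,C\otimes^!M)\cong\Hom^0(\DD'C,M)$; see \cite[\S4.4]{DG}. By \ref{ss}(b), the functor $\DD'$ is a duality on $\Coh_Y(Z)$. By Theorem~\ref{main}, this identifies $\Theta$ with the restricted Yoneda functor of a compactly generated triangulated category. Such a functor reflects isomorphisms, and the other two assertions are proved for it in \cite[\S1]{Kr00}.
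\end{proof}

\begin{rmk}\label{final}
Characteristic zero is used in \ref{indcoh}(a) and in Lemma~\ref{bases}. It cannot be omitted: in positive characteristic, $\QC(B\mathbb{G}_a)$ has no nonzero compact objects \cite[Prop.~3.1]{HNR}. Quasi-smoothness is needed to define singular support. It also ensures that the Postnikov tower in Proposition~\ref{model} is finite, so that finitely many gerbes suffice and $f_*$ preserves coherence.
\end{rmk}

\end{document}
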